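\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\title[Equidistribution of preperiodic parameters]{Exponential equidistribution of preperiodic parameters in arbitrary families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\dd}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\claim}[1]{\medskip\noindent\emph{Claim~#1}:}
\DeclareMathOperator{\supp}{Supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{exam}[prop]{Example}

\begin{document}

\begin{abstract}
Let $a$ be a marked point in a holomorphic family of rational maps of degree $d$. We show that the hypersurfaces $f^n(a)=f^k(a)$ equidistribute towards the bifurcation current of $a$, exponentially fast and uniformly in $k<n$. The parameter space is any connected complex manifold, and $a$ need not be critical. This removes the global assumption from a theorem of Dujardin and Favre, and makes it quantitative. When $k=o(n)$ the speed is $d^{-n+o(n)}$, and this exponent is optimal. In particular, the periodic points of every rational map equidistribute at that speed.
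\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Much of what is known about bifurcations of rational maps is obtained by following a single orbit as the parameter moves. By the work of Ma\~n\'e-Sad-Sullivan~\cite{MSS} and Lyubich~\cite{Ly}, the critical orbits detect all instabilities, and DeMarco~\cite{DeM1,DeM2} showed how to measure the instability of an orbit by a positive closed current. A guiding principle, which goes back to Levin~\cite{Le}, is that this current describes the distribution of the parameters at which the orbit is finite. Here we establish this principle in all holomorphic families, with an exponentially small error.

\begin{center}$\diamond$\end{center}

Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of rational maps of degree $d\ge2$ over a connected complex manifold. A \emph{marked point} is a holomorphic map $a:\Lambda\to\PP^1$. We write $a_n(\la)=f_\la^n(a(\la))$. The point $a$ is \emph{passive} where $(a_n)$ is a normal family, and \emph{active} elsewhere. Its \emph{bifurcation current} is $T=\lim d^{-n}a_n^*\omega$, where $\omega$ is the Fubini-Study form.

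Dujardin and Favre~\cite[Theorems~1 and~4.2]{DF} proved that if $a$ is critical, the normalized divisors $[a_n=a_{k(n)}]$ converge to $T$ for every sequence $0\le k(n)<n$. They need a global assumption: either $\Lambda$ is quasi-projective, or it is covered by curves on which $a$ is attracted by a cycle outside a compact set (see also~\cite{Du}). Okuyama~\cite{O1} removed the assumption for $k=0$, still for a critical point. Neither result gives a speed.

To state our theorem we need some notation. Call a superattracting periodic point \emph{persistent} if it remains superattracting when the parameter moves. Such a point $s$, of period $m$, has a mean degree $\delta_s\in(1,d]$, which is the $m$-th root of the local degree of $f^m_\la$ at $s(\la)$ for generic $\la$. One has $\delta_s=d$ exactly when $s$ is exceptional for all parameters. We let $\delta$ be the largest of the $\delta_s$ which are less than $d$, with $\delta=1$ if there is none. We let $\mathsf e_p\in\{0,1,2\}$ be the number of persistent exceptional points fixed by $f^p$.

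Finally, $\Per(n,k)$ denotes the divisor $\{a_n=a_k\}$, with its multiplicities, from which we delete the components where $a$ is a persistent exceptional point. If $a$ is critical and not persistently preperiodic, there is nothing to delete, since no other critical point can collide with one of multiplicity $d-1$.

\begin{theo}\label{t:main}
Let $(f_\la)_{\la\in\Lambda}$ be any holomorphic family of rational maps of degree $d\ge2$, and let $a$ be a marked point which is not persistently preperiodic. For every compact set $K\subset\Lambda$ there is a constant $C$ such that
$$
\Big|\big\langle[\Per(n,k)]-\big(d^n+(1-\mathsf e_{n-k})d^k\big)T,\ \varphi\big\rangle\Big|
\le C\Big(\delta^k+e^{Cn^{3/4}}d^{\min(k,\,n-k)}\Big)\|\varphi\|_{C^2}
$$
for all $0\le k<n$ and all test forms $\varphi$ of class $C^2$ supported in $K$.
\end{theo}

Thus the convergence theorem of~\cite{DF} holds with no assumption on $\Lambda$, and for all marked points. After normalization the error is $O(\theta^n)$ for every $\theta>\max(\delta/d,\,d^{-1/2})$, uniformly in $k$. It is $d^{-n+o(n)}$ when $k=o(n)$, and $(\delta/d)^ne^{o(n)}$ when $n-k=o(n)$. These last two exponents are optimal (Example~\ref{ex:sharp}). We do not know whether the factor $d^{\min(k,n-k)}$ can be removed in the intermediate range.

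Speeds were previously known in particular algebraic families. Favre and Rivera-Letelier~\cite{FRL} obtained one for unicritical polynomials by arithmetic methods. Gauthier-Vigny~\cite{GV1} and Gauthier-Okuyama-Vigny~\cite{GOV} treated centers of hyperbolic components in the moduli spaces of polynomials and of rational maps. For centers in the unicritical family, the bound $O(nd^{-n})$ of~\cite{GV1} has a better subexponential factor than ours.

The same method applies to a second marked point taken as a target.

\begin{theo}\label{t:target}
Assume that $a$ is active at some parameter, and let $b$ be a marked point which is not a persistent superattracting point. With $K$ and $\varphi$ as above, there is a constant $C$ such that
$$\big|\big\langle[a_n=b]-d^nT,\ \varphi\big\rangle\big|\le Ce^{Cn^{3/4}}\|\varphi\|_{C^2}$$
whenever $a_n\not\equiv b$. If $b$ is a persistent superattracting point, the same holds with the bound $C\delta_b^n\|\varphi\|_{C^2}$.
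\end{theo}

The convergence $d^{-n}[a_n=b]\to T$ was proved by Chio and Roeder~\cite{CR}, without a speed, when the family and the marked points are algebraic and defined over $\overline{\mathbb Q}$. For preimages of a point under a single map, sharper bounds are known, see~\cite{DO,HJ,O2}.

Taking a constant family over $\Lambda=\PP^1$, with $a(\la)=\la$ and $k=0$, we get from Theorem~\ref{t:main} the following statement in dynamical space.

\begin{coro}\label{c:per}
Let $f$ be any rational map of degree $d\ge2$, and $\mu_f$ its measure of maximal entropy. There is a constant $C$ such that for all $n\ge1$ and $\varphi\in C^2(\PP^1)$,
$$\Big|\frac1{d^n+1}\sum_{f^n(z)=z}\varphi(z)-\int\varphi\,d\mu_f\Big|\le C\,\frac{e^{Cn^{3/4}}}{d^n}\,\|\varphi\|_{C^2},$$
where periodic points are counted with multiplicity.
\end{coro}

Okuyama~\cite{O2} recently obtained the speed $d^{-n+o(n)}$ under a form of ``Hypothesis~H'' on clusters of periodic orbits, which is known for unicritical polynomials. For general maps, Gauthier and Vigny~\cite{GV2} obtained $(nd^{-n})^{1/2}$, for the larger class of $C^1$ test functions.

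\begin{center}$\diamond$\end{center}

All these results reduce to showing that $a_n$ cannot be extremely close to its target $b$ on a small disk. Suppose that it is, and let $\Omega$ be the surrounding component of the set where $a_n$ and $b$ are moderately close. Since $a$ is active, $\Omega$ has a substantial boundary. As a result, a low level curve of the Green function of $\Omega$ cannot be covered by few disks lying well inside $\Omega$.

We contradict this by pulling $b$ back along the orbit of $a$, by blocks of $\ell$ iterates. The map $f^\ell$ has only $O(\ell)$ critical values, so a mild subdivision of the parameter disk makes its inverse branches single valued. There are $d^\ell$ branches. However, $a$ follows them on disjoint parts of a planar domain, and only a few of these parts carry significant harmonic measure.

Several ideas here are borrowed. Subdividing by blocks at a small cost per block is the scheme of Yomdin~\cite{Yo}. Splitting a subharmonic function into pieces with disjoint supports is in the spirit of the Denjoy-Carleman-Ahlfors theorem and of the work of Eremenko and Sodin~\cite{ES}. The rarity of close returns of critical points is due to Przytycki~\cite{Pr}. Estimates of this kind were combined with Green functions by Drasin and Okuyama~\cite{DO} for a single map. When $a$ is everywhere passive we use the classification in~\cite{DF}.

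\begin{center}$\diamond$\end{center}

Section~\ref{s:gen} collects facts on marked points, and Section~\ref{s:disk} four lemmas of function theory. The main estimate is proved in Section~\ref{s:main}, and is applied to the various targets in Section~\ref{s:targets}. Theorems~\ref{t:main} and~\ref{t:target} are deduced in Section~\ref{s:cv}.

\section{Generalities on marked points}\label{s:gen}

\subsection{The bifurcation current}
We normalize $dd^c=\frac i\pi\partial\bar\partial$ and $\int\omega=1$. The chordal distance is $\rho(x,y)=|\tilde x\wedge\tilde y|/(\|\tilde x\|\,\|\tilde y\|)\le1$, where a tilde denotes a lift to $\mathbb C^2$. A \emph{unitary coordinate} is one obtained from the standard coordinate by a rotation of the sphere. In such a coordinate $\rho(z,z')\le|z-z'|$, and $|z-z'|\le2\rho(z,z')$ if $|z|,|z'|\le1$. For marked points $x\not\equiv y$ we have
\begin{equation}\label{e:PL}
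dd^c\log\rho(x,y)=[x=y]-x^*\omega-y^*\omega .
\end{equation}

Over a polydisk, choose holomorphic lifts $\tilde f$ and $\tilde a$, and put $\tilde a_n=\tilde f^n(\tilde a)$. The function $\log\|\tilde f_\la(\tilde z)\|-d\log\|\tilde z\|$ is bounded, locally uniformly in $\la$. Hence $d^{-n}\log\|\tilde a_n\|$ converges to a continuous psh function $\cG$ with $T=dd^c\cG$, and
\begin{equation}\label{e:T}
a_n^*\omega=d^nT+dd^c\gamma_n,\qquad \gamma_n=\log\|\tilde a_n\|-d^n\cG ,
\end{equation}
where the $\gamma_n$ are locally uniformly bounded.

If $a$ is everywhere passive, \eqref{e:T} gives $T=0$. Conversely, if $T=0$ then $\cG=\operatorname{Re}h$ with $h$ holomorphic. The maps $e^{-d^nh}\tilde a_n$ are then locally bounded away from $0$ and $\infty$, so $a$ is passive.

\subsection{Persistent superattracting cycles}
Suppose that the $2d-2$ critical points are marked. Let $S$ be the finite set of marked points formed by the orbits of the persistently periodic critical points. These are the persistent superattracting points. They are permuted by $f$, and their graphs are disjoint because they are simple roots of an equation $f^m(z)=z$. Let $S_p\subset S$ consist of those fixed by $f^p$. We put $\rho(z,S)=1$ if $S$ is empty.

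We say that the family is \emph{prepared} if $\Lambda$ is a polydisk, the critical points are marked, and so are the $d$ preimages of each $s\in S$.

\begin{lem}\label{l:prepared}
There is a holomorphic map $\pi$ from a polydisk of dimension $\dim\Lambda$ onto $\Lambda$, such that the family $(f_{\pi(\la)})$ is prepared, and every compact subset of $\Lambda$ lies in the image of a compact set.
\end{lem}

\begin{proof}
The orderings of the critical points form a finite branched cover of $\Lambda$. Take a desingularization of an irreducible component which dominates $\Lambda$. Repeat this with the preimages of the points of $S$. We obtain a connected manifold $\Lambda'$ of the same dimension and a proper surjection $\Lambda'\to\Lambda$. By a theorem of Forn\ae ss and Stout~\cite{FS}, every connected paracompact complex manifold is the image of a polydisk under a locally biholomorphic map. We apply it to $\Lambda'$.
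\end{proof}

The Jacobian of $\pi$ is locally bounded, so $L^1_{\rm loc}$ estimates for a function $h\circ\pi$ imply the same estimates for $h$. Moreover, $\pi$ sends open sets to sets with interior, so the two families have the same persistent superattracting points. In the original family these points therefore form a finite unramified cover of $\Lambda$, and sums over $S$ or $S_p$ are well defined.

For the rest of this section the family is prepared and $K\subset\Lambda$ is compact. We often omit $\la$ from the notation.

\begin{lem}\label{l:S}
There is $0<\rho_0<1/20$ with the following properties for $\la\in K$. Distinct points of $S$ are at distance at least $4\rho_0$. If $s\in S$, $\rho(z,s)\le\rho_0$ and $p\ge1$, then
$$\tfrac12\rho(z,s)\le\rho(f^pz,z)\le\tfrac32\rho(z,s)\ \text{ if } s\in S_p,\qquad \rho(f^pz,z)\ge\rho_0\ \text{ if } s\notin S_p.$$
\end{lem}

\begin{proof}
Let $m$ be the period of $s$. For small $\rho_0$ we have $\rho(f^mz,s)\le\frac12\rho(z,s)$, which gives the first case. It also gives $\rho(f^pz,f^ps)\le C\rho_0$ for all $p$, with $C$ independent of $\rho_0$. The second case follows since the graphs are disjoint.
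\end{proof}

For $0\le k<n$ and $p=n-k$, we define
$$W_p(\la,z)=\sum_{s\in S_p}\log\rho(z,s(\la))-\log\rho(f^p_\la z,z),\qquad w_{n,k}(\la)=W_p(\la,a_k(\la)).$$
The function $W_p$ extends continuously across the graphs of $S_p$, and takes its values in $(-\infty,+\infty]$. By Lemma~\ref{l:S}, there is $C$ independent of $n$ and $k$ such that on $K$,
\begin{equation}\label{e:w}
-C\le w_{n,k}\le-\log\rho(a_n,a_k),\qquad\text{and } w_{n,k}\le C\text{ where }\rho(a_k,S)\le\rho_0 .
\end{equation}
The lemma also shows that the divisors $[a_n=a_k]$ and $[a_k=s]$ coincide near $\{a_k=s\}$ if $s\in S_p$, and are disjoint otherwise. So if $a$ is not persistently preperiodic, then $dd^c(-w_{n,k})\ge-a_n^*\omega-a_k^*\omega$, and
\begin{equation}\label{e:per}
[\Per(n,k)]=[a_n=a_k]-\sum_{s\in S_p,\ \delta_s=d}[a_k=s].
\end{equation}

\subsection{Preimages}

\begin{lem}\label{l:onestep}
Uniformly in $\la\in K$ and $z,x\in\PP^1$, we have
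\begin{equation}\label{e:factor}
\log\rho(fz,x)=\sum_{f(x')=x}\log\rho(z,x')+O(1),
\end{equation}
where preimages are counted with multiplicity. Moreover, with $c$ running over the marked critical points,
$$\rho(z,f^{-1}x)\le C\rho(fz,x)^{1/d}\quad\text{and}\quad\rho(z,f^{-1}x)\le C\rho(fz,x)\prod_c\rho(z,c)^{-2}.$$
\end{lem}

\begin{proof}
For $\|\tilde x\|=1$, the binary forms $\tilde f(\tilde z)\wedge\tilde x$ vary in a compact set of nonzero forms. Factoring them gives~\eqref{e:factor}, and the first inequality follows.

Factoring the Jacobian of $\tilde f$ shows in the same way that the spherical derivative $\Delta$ of $f$ at $z$ is comparable to $\prod_c\rho(z,c)$. Second derivatives are bounded. So $f$ has an inverse branch sending $fz$ to $z$, defined on a ball of radius $\Delta^2/C$, with Lipschitz constant $C/\Delta$. This gives the second inequality when $x$ is in that ball. Otherwise it follows from $\rho\le1$.
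\end{proof}

\section{Holomorphic maps on a disk}\label{s:disk}

Disks are open and round, and $\alpha D$ is the disk $D$ dilated by $\alpha$ about its center. We say that $y$ is \emph{tame over $D$} if it is a holomorphic map $8D\to\PP^1$ whose image has diameter at most $1/10$. By Montel's theorem, there is an absolute constant $\kappa\ge10$ such that every holomorphic map $\kappa D\to\PP^1\setminus\{0,1,\infty\}$ is tame over $D$.

\begin{lem}\label{l:jensen}
Let $U\Subset\dd$ and $A\ge1$. Let $\phi$ be holomorphic on $\dd$, with $|\phi|\le e^A$ and $\max_{|\la|\le1/2}|\phi|\ge e^{-A}$. There is a set $Z$ of at most $CA$ zeros of $\phi$ such that $|\phi(\la)|\ge(h/2)^{CA}$ whenever $\la\in U$, $0<h\le1$ and $\operatorname{dist}(\la,Z)\ge h$. Here $C$ depends only on $U$.
\end{lem}

\begin{proof}
Take a disk $U'\Subset\dd$ containing the closures of $U$ and $\frac12\dd$. By Jensen's formula, $\phi$ has at most $CA$ zeros in $U'$, counted with multiplicity. Divide $\phi$ by the corresponding Blaschke product $P$ of $\dd$, and apply Harnack's inequality to $A-\log|\phi/P|$ on $U'$. Each factor of $P$ has modulus at least $h/2$ at $\la$.
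\end{proof}

\begin{lem}\label{l:whitney}
Let $D\subset\dd$ be a disk of radius $h_0$, let $0<h\le h_0$ and $0<r<1$, and let $Z$ be finite. Then $D$ is covered by at most $C\big((h_0/h)^2+|Z|\log(2/r)\big)$ disks $D'$ which meet $D$, have radius at most $h$, and either have radius less than $r$ or satisfy $\kappa D'\cap Z=\emptyset$.
\end{lem}

\begin{proof}
To a square associate the concentric disk $D'$ whose radius is the side length. Start from a grid of mesh $h$, keep only the squares meeting $D$, and cut a square into four as long as its disk satisfies neither alternative. At most $C|Z|$ squares of each size are cut.
\end{proof}

The next lemma is a weak form of the Denjoy-Carleman-Ahlfors principle. Its proof is the classical growth lemma of Landis.

\begin{lem}\label{l:few}
Let $u$ be continuous and subharmonic on $4D$, with $0\le u\le A$. For each component $F$ of $\{u>0\}$, the function $u1_F$ is subharmonic, and $dd^cu=\sum_F dd^c(u1_F)$. The components can be numbered so that $dd^c(u1_{F_j})(D)\le CAe^{-\sqrt j/C}$, with $C$ absolute.
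\end{lem}

\begin{proof}
The function $u1_F$ is continuous and satisfies the local submean inequality. The formula for $dd^cu$ follows by monotone convergence.

Assume that $D$ has radius $1$, and number the components by decreasing area. Then $F_j$ has area at most $16\pi/j$, so it fills at most half of any disk of radius $h=\sqrt{32/j}$. If such a disk lies in $4D$, the value of $u1_{F_j}$ at its center is at most half the supremum on the disk. Iterating, we get $u1_{F_j}\le2^{-\lfloor2/h\rfloor}A$ on $2D$. Jensen's formula concludes the proof.
\end{proof}

\begin{lem}\label{l:track}
Let $x_1,\dots,x_N$ be tame over $D$, with disjoint graphs, and let $t\ge10$. Let $F\subset4D$ be connected, and let $x:F\to\PP^1$ be continuous with $\min_i\rho(x,x_i)<e^{-t}$ on $F$. Then for some $i$ we have $\rho(x,x_i)\le CNe^{-t/9}$ on the whole of $F$, with $C$ absolute.
\end{lem}

\begin{proof}
The sets $O_i=\{\rho(x,x_i)<e^{-t}\}$ form an open cover of $F$. Suppose that $O_i$ meets $O_j$ with $i\ne j$. In a suitable unitary coordinate, $-\log|x_i-x_j|$ is positive and harmonic on $8D$, and it is at least $t-\log4$ at a point of $4D$. Harnack's inequality gives $\rho(x_i,x_j)\le Ce^{-t/9}$ on $4D$. Since $F$ is connected, any two nonempty $O_i$ are linked by a chain of at most $N$ such intersections.
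\end{proof}

\section{The main estimate}\label{s:main}

In this section and the next one, the family is prepared and $T\ne0$. We fix a marked point $b_0\notin S$; if no target is given, take $b_0=a$. We work near a given point of the unit polydisk $\Lambda$, which we move to the origin by an automorphism.

\subsection{Test disks}
The potential $\cG$ is not harmonic on every line through $0$. Otherwise $\int\cG\,\Delta\phi$ would vanish for every test function $\phi$ invariant under $\la\mapsto e^{i\theta}\la$, which forces $T=0$. So there are $\xi\in\Lambda$ and a test function $\chi\ge0$ on $\dd$ with $\int\cG(\zeta\xi)\,dd^c\chi(\zeta)>1$. Increasing $\chi$, we assume that $\chi\ge2$ on $\frac12\dd$. Fix disks $U_1\Subset U_2\Subset\dd$ centered at $0$, with $\supp\chi\subset U_1$.

Moving $\xi$ slightly, we may assume that at $\la_*=\xi/2$ no marked critical point outside $S$ is periodic, and that $b_0(\la_*)\notin S(\la_*)$. We conjugate the family by a fixed M\"obius map so that $0,1,\infty$ are strictly preperiodic under $f_{\la_*}$. This changes $\log\rho$ by a bounded amount only.

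The \emph{horizontal test disks} are the families over $\dd$ obtained by pulling back under
$$\zeta\mapsto\zeta\xi+(1-2\zeta)v,\qquad v\in V,$$
where $V$ is a small ball centered at $0$. Such a disk passes through $v$ at $\zeta=0$ and through $\la_*$ at $\zeta=1/2$. If $V$ is small enough, their closures lie in the interior of a compact convex set $K\subset\Lambda$, and on each of them
\begin{equation}\label{e:active}
\langle T,\chi\rangle\ge1 .
\end{equation}

Call a parameter $\la\in K$ \emph{$n$-regular} if $\rho(f^jc,c)\ge\exp(-n^2d^j)$ at $\la$, for $1\le j\le\lceil\sqrt n\,\rceil$ and every marked critical point $c\notin S$.

A \emph{vertical test disk} (for the integer $n$) is a constant family $f_\la$ over $\dd$, with $\la$ $n$-regular, whose marked point is $a(\zeta)=H\zeta$ in some unitary coordinate. Its marked critical points and its set $S$ are the constants inherited from $\la$. Its bifurcation current is $a^*\mu_{f_\la}$. The measures $\mu_{f_\la}$, $\la\in K$, have uniformly bounded potentials, so they give mass $O(1/\log H)$ to $\{|z|\ge H/2\}$. We fix $H$ so large that~\eqref{e:active} holds on vertical disks too.

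From now on, $C$ denotes constants which do not depend on $n$, on $k$ or on the test disk, and $n$ is larger than such a constant. We write $\la$ again for the variable in a test disk.

Fix $L\ge2$ such that each $f_\la$, $\la\in K$, is $L$-Lipschitz. We also require that $f^j(x)$ be $L^{j+1}$-Lipschitz on $K$ and on all test disks, whenever $x$ is $a$, $b_0$, $0$, $1$, $\infty$ or a marked critical point. We use the scales
\begin{gather*}
r=L^{-2n},\qquad q=\lceil n^{1/2}\rceil,\qquad \ell=\lceil n^{3/4}\rceil,\qquad R=\lceil n/\ell\rceil,\qquad\tau=n^2d^q,\\
B=n\,d^{(2d-2)(1+\ell/q)},\qquad t_j=n^2\tau B^{R-j}\quad(0\le j\le R).
\end{gather*}
Observe that $R=O(n^{1/4})$ and $\log t_0=O(n^{1/2})$.

\subsection{A lower bound for the distance to the target}
On a test disk, let $b$ be either $b_0$ or $a_k$ with $0\le k<n$. Choose a regular value $\e_0\in(\rho_0/4,\rho_0/2)$ of $\rho(a_n,b)$. Let $\Omega$ be the component of $\{\la\in\dd,\ \rho(a_n,b)<\e_0\}$ containing $0$, or the empty set if there is none.

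Given a finite set $Z\ni0$, call a disk $D$ \emph{admissible} if it meets $U_1$, its radius lies in $[r,L^{-2\ell}]$, and $\kappa D\cap Z=\emptyset$. Then $\kappa D\subset U_2$, and $8D$ is at distance at least $r$ from $Z$.

\begin{prop}\label{p:key}
Let $0\le m\le n$ and $t\ge t_0$, and let $Z\ni0$ have at most $d^{2n}$ elements. Assume that for every admissible disk $D$, and every nonempty connected set $F\subset\Omega\cap4D$ on which $\rho(a_n,b)\le e^{-t}$, the following hold.
\begin{itemize}
\item[(a)] All parameters in $F$ are $n$-regular, and $\rho(b,S)\ge e^{-\tau}$ on $F$.
\item[(b)] There is a map $y_0$, tame over $D$, such that $\rho(a_m,y_0)\le e^{-t_0}$ on $F$, and $\rho(a_n,b)\le2L^n\rho(a_m,y_0)+e^{-t_0}$ on $4D$.
\end{itemize}
Then
$$\max_{|\la|\le r}\log\rho(a_n,b)\ge-e^{Cn^{3/4}}\,t\,|Z| .$$
\end{prop}

\begin{proof}
We begin with a lemma, whose proof is postponed to the end of the section.

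\begin{lem}\label{l:subh}
There is a point of $\supp\chi$ at which $\rho(a_n,b)\ge1/10$. On $\{\rho(a_n,b)<1/10\}$ there is a continuous function $\beta$, with $|\beta|\le C$, such that $\log\rho(a_n,b)+\beta$ is subharmonic.
\end{lem}

Put $\eta=e^{-C_1n^{3/4}}/|Z|$ and $M=n^2t/\eta$. The constant $C_1\ge1$ will be chosen at the end. The constants $C$ below do not depend on it; only the lower bound on $n$ does. In particular we may assume that $\eta\ge d^{-3n}$. Suppose, for a contradiction, that $\rho(a_n,b)\le e^{-M}$ for $|\la|\le r$.

By the choice of $\e_0$, the domain $\Omega$ is regular for the Dirichlet problem. Let $G$ be its Green function with pole at $0$, extended by zero, so that $0\le G\le-\log|\la|$ on $\dd$. Set $u=\max(G-\eta,0)$. Then $dd^cu=\sigma-[0]$, where $\sigma$ is a positive measure carried by $\{G=\eta\}$.

\claim1 $\rho(a_n,b)\le e^{-t}$ on $\{G\ge\eta\}$, and $\sigma(U_1)\ge1/(Cn)$.

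By Lemma~\ref{l:subh} and the maximum principle,
$$\log\rho(a_n,b)\le C-\frac{MG}{\log(1/r)}\quad\text{on }\Omega\cap\{|\la|\ge r\}.$$
This gives the first assertion. The same lemma and the Lipschitz bounds give a disk $D_*$ of radius $r$, centered in $\supp\chi$ and disjoint from $\Omega$. Let $G_1$ be the Green function of $U_1$. Since $u\ge0$, the Riesz decomposition gives
$$u\ge G_1(\cdot,0)-\int_{U_1}G_1(\cdot,\zeta)\,d\sigma(\zeta)\quad\text{on }U_1 .$$
Averaging over $D_*$, we get $0\ge1/C-Cn\,\sigma(U_1)$.

\claim2 let $D$ be a disk with $4D\subset\dd$. If $\rho(a_n,b)<\e_0$ on $4D$, or if $D$ has radius less than $r$, then $\sigma(D)\le C\eta$.

We may assume that $G=\eta$ at some point of $D$. In the second case, Claim~1 gives $\rho(a_n,b)\le e^{-t}+10rL^{n+1}<\e_0$ on $4D$. So $4D\subset\Omega$ in both cases. If $0$ belonged to $3D$, comparison with the Green function of $4D$ would give $G\ge1/C>\eta$ on $D$. Hence $G$ is positive and harmonic on $3D$. By Harnack's inequality $u\le C\eta$ on $2D$, and Jensen's formula proves the claim.

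\medskip

We now pull back by blocks. Set $m_i=\max(m-i\ell,0)$ and $\ell_i=m_i-m_{i+1}$, so that $m_R=0$. A \emph{chain of length $j\le R$} is a sequence $(D_i,F_i,y_i)_{0\le i\le j}$ with the following properties.
\begin{itemize}
\item[-] $D_i$ is a disk of radius at least $r$, and $F_i$ is a component of $\{u>0\}\cap4D_i$.
\item[-] $y_i$ is tame over $D_i$, and $\rho(a_{m_i},y_i)\le e^{-t_i}$ on $F_i$.
\item[-] $D_0$ is admissible, and $y_0$ is as in~(b).
\item[-] For $i<j$: $8D_{i+1}\subset2D_i$, $F_{i+1}\subset F_i$, and $\rho(f^{\ell_i}y_{i+1},y_i)\le e^{-t_i}$ on $8D_{i+1}$.
\end{itemize}
By Claim~1, for admissible $D_0$ every component $F_0$ satisfies (a) and (b), and so gives a chain of length $0$. Let $\mu_j$ be the supremum of $dd^c(u1_{F_j})(D_j)$ over all chains of length $j$, with $\mu_j=0$ if there is none.

If $D$ has radius at least $r$ and $0\notin8D$, then $u\le Cn$ on $4D$. Since $\sum_{j>n^3}Cne^{-\sqrt j/C}\le d^{-3n}$, Lemma~\ref{l:few} shows that
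\begin{equation}\label{e:few}
\text{all but $n^3$ components of $\{u>0\}\cap4D$ contribute at most $\eta$ in total to $\sigma(D)$.}
\end{equation}

\claim3 $\mu_R\le C\eta$.

Take a chain of length $R$, and write $D=D_R$, $F=F_R$. We may assume that $F$ meets $D$. By the maximum principle $F$ is not relatively compact in $4D$, so it contains an arc crossing the annulus $3D\setminus D$. By Beurling's projection theorem~\cite[Chapter~III]{GM}, the harmonic measure of this arc in $8D$ is at least $1/C$ on $4D$.

Both $a$ and $y_R$ are tame over $D$. In a suitable unitary coordinate we have $|a-y_R|\le1$ on $8D$, and $|a-y_R|\le2e^{-t_R}$ on the arc. The two constants theorem yields $\rho(a,y_R)\le2e^{-t_R/C}$ on the whole of $4D$. Iterating forward along the chain, we obtain
$$\rho(a_m,y_0)\le L^n\big(2e^{-t_R/C}+Re^{-t_R}\big)\le L^{-2n}\quad\text{on }4D .$$
By (b), $\rho(a_n,b)<\e_0$ on $4D$, and Claim~2 applies.

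\claim4 $\mu_j\le Cn^5t_0(\mu_{j+1}+\eta)$ for $j<R$.

Take a chain of length $j$. We need a second lemma, also proved below.

\begin{lem}\label{l:pull}
Let $\la\in F_0$, and suppose that $\rho(a_{m_j}(\la),x)\le2e^{-t_j}$. Then some $x'\in f_\la^{-\ell_j}(x)$ satisfies $\rho(a_{m_{j+1}}(\la),x')<e^{-nt_{j+1}/2}$.
\end{lem}

Let $\mathcal V$ consist of the marked points $f^i(c)$, with $c$ critical and $1\le i\le\ell_j$, together with $f^{\ell_j}(0)$, $f^{\ell_j}(1)$ and $f^{\ell_j}(\infty)$. It has at most $Cn$ elements. They are all tame over $D_j$, because the radius of $D_j$ is at most $L^{-2\ell}$.

Let $\la_j$ be the center of $D_j$, and use a unitary coordinate in which $y_j(\la_j)=0$. Comparing areas, we find a complex number $\e$ with $|\e|\le e^{-t_j}$ and $|\e-v(\la_j)|\ge e^{-2t_j}$ for all $v\in\mathcal V$. Put $y=y_j+\e$. If the graph of $v\in\mathcal V$ meets that of $y$, then $|y-v|\le1$ on $8D_j$, and by Jensen's formula $y-v$ has at most $2t_j$ zeros in $2D_j$. Let $Z'$ be the set of all these zeros, so that $|Z'|\le Cnt_0$.

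Apply Lemma~\ref{l:whitney} to $D_j$ and $Z'$, with $h_0/h=2\kappa$. We get a cover of $D_j$ by at most $Cn^2t_0$ disks $D'$, with $\kappa D'\subset2D_j$. Those of radius less than $r$ have $\sigma(D')\le C\eta$ by Claim~2.

Let $D'$ be one of the others. Over $\kappa D'$, the map $y$ avoids the critical values of $f^{\ell_j}$ and the images of $0,1,\infty$ under $f^{\ell_j}$. Its preimages under $f^{\ell_j}$ therefore form $d^{\ell_j}$ disjoint holomorphic graphs which omit $0,1,\infty$. They are thus tame over $D'$.

Let $F'\subset F_j$ be a component of $\{u>0\}\cap4D'$. By Lemmas~\ref{l:pull} and~\ref{l:track}, one of these preimages, say $y_{j+1}$, satisfies
$$\rho(a_{m_{j+1}},y_{j+1})\le Cd^{\ell}e^{-nt_{j+1}/18}\le e^{-t_{j+1}}\quad\text{on }F'.$$
So $(D',F',y_{j+1})$ extends the chain. By~\eqref{e:few}, we get $dd^c(u1_{F_j})(D')\le n^3\mu_{j+1}+\eta$. Summing over the disks $D'$ proves the claim.

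\medskip

We can now conclude. By Claims~3 and~4,
$$\mu_0+\eta\le C(Cn^5t_0)^R\eta\le e^{Cn^{3/4}}\eta .$$
Apply Lemma~\ref{l:whitney} to $U_1$ and $Z$, with $h=L^{-2\ell}$. Each disk of the cover is admissible or has radius less than $r$. Claims~1 and~2 and~\eqref{e:few} give
$$\frac1{Cn}\le\sigma(U_1)\le C\big(L^{4\ell}+n|Z|\big)\,n^3(\mu_0+\eta)\le e^{Cn^{3/4}}|Z|\,\eta=e^{(C-C_1)n^{3/4}}.$$
This is impossible if $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:subh}]
Write $x=a_n$ and $y=b$. On the open set $O=\{\rho(x,y)<1/10\}$, consider the bounded smooth function
$$\psi=-\tfrac12\log\big(1-\rho(x,y)^2\big)=\tfrac12\log(1+|x|^2)+\tfrac12\log(1+|y|^2)-\log|1+x\bar y| .$$
Put $X=|x'|/(1+|x|^2)$ and $Y=|y'|/(1+|y|^2)$. Then
$$2\,\partial_\la\partial_{\bar\la}\psi=X^2+Y^2-2\operatorname{Re}\frac{x'\,\overline{y'}}{(1+x\bar y)^2}\ge X^2+Y^2-\frac{2XY}{0.99}.$$
Since $3X^2+\frac{11}2Y^2\ge\sqrt{66}\,XY\ge8XY/0.99$, we obtain $4\,dd^c\psi\ge x^*\omega-\frac32y^*\omega$.

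Now $y^*\omega=d'T+dd^c\gamma$ with $|\gamma|\le C$, where $d'=0$ if $b=b_0$ and $d'=d^k$ if $b=a_k$. In both cases $d'\le d^n/2$, so~\eqref{e:T} gives
\begin{equation}\label{e:dom}
\tfrac14d^nT\le dd^c\psi_1\ \text{ on }O,\qquad\text{where }\psi_1=4\psi-\gamma_n+\tfrac32\gamma,\quad|\psi_1|\le C.
\end{equation}
If $O$ contained $\supp\chi$, then~\eqref{e:active} would give $d^n\le C$. This proves the first assertion. By~\eqref{e:PL}, we have $dd^c(\log\rho(x,y)+\gamma_n+\gamma)\ge-\frac32d^nT$. In view of~\eqref{e:dom}, we may take $\beta=\gamma_n+\gamma+6\psi_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:pull}]
By (a) and Claim~1, we have $\rho(a_n,S)\ge e^{-\tau}/2$ at $\la$. As $S$ is invariant, $\rho(a_i,S)\ge L^{-n}e^{-\tau}/2\ge e^{-2\tau}$ for all $i\le n$.

Call a time $i\in[m_{j+1},m_j)$ \emph{critical} if $\rho(a_i,c)<e^{-2\tau}$ for some marked critical point $c$. Necessarily $c\notin S$. Two critical times $i<i'\le i+q$ with the same $c$ would give
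$$\rho(f^{i'-i}c,c)\le(L^q+1)e^{-2\tau}<e^{-\tau},$$
whereas $\la$ is $n$-regular. So there are at most $N=(2d-2)(1+\ell/q)$ critical times.

Pull $x$ back one step at a time, always choosing the preimage closest to $a_i$. By Lemma~\ref{l:onestep}, a bound $e^{-\theta}$ on the distance becomes $e^{-\theta/d+C}$ at a critical time, and $e^{-\theta+C\tau}$ at any other time. The final exponent is at least
$$d^{-N}t_j-C\ell\tau=nt_{j+1}-C\ell\tau>nt_{j+1}/2 .\qedhere$$
\end{proof}

\section{The three targets}\label{s:targets}

We now check the assumptions of Proposition~\ref{p:key} in three situations. The map $y_0$ will be $b_0$, then $a_k$, and finally an approximate periodic point.

\begin{prop}\label{p:three}
For large $n$, on every horizontal test disk and for all $0\le k<n$:
\begin{enumerate}
\item $\max_{|\la|\le r}\log\rho(a_n,b_0)\ge-e^{Cn^{3/4}}$;
\item $\min_{|\la|\le r}w_{n,k}\le e^{Cn^{3/4}}d^{k}$;
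\item $\min_{|\la|\le r}w_{n,k}\le e^{Cn^{3/4}}d^{n-k}$.
\end{enumerate}
For $k=0$, the second estimate also holds on vertical test disks.
\end{prop}

Assumption (a) will come from the following lemma.

\begin{lem}\label{l:regular}
On a horizontal test disk there is a set $Z_0\ni0$ of at most $Cd^q$ points with the following property. If $\la\in U_2$ is at distance at least $r$ from $Z_0$, then $\la$ is $n'$-regular for all $n/2\le n'\le n$, and $\rho(b_0,S)\ge e^{-\tau}$ at $\la$.
\end{lem}

\begin{proof}
Let $c\notin S$ be a marked critical point. At $\la_*$ we have $\rho(f^jc,c)\ge e^{-Cj}$ for all $j\ge1$. We recall the argument from~\cite{Pr}. Since $c$ is critical, $\rho(f^jz,f^jc)\le CL^j\rho(z,c)^2$. If $h=\rho(f^jc,c)<1/(8CL^j)$ for some $j$, then $f^j$ maps the ball of radius $2h$ about $c$ into the ball of radius $3h/2$. So $c$ converges to an attracting cycle. As $c$ is not periodic, we then have $\inf_j\rho(f^jc,c)>0$.

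On the test disk, $\log\|\tilde f^j(\tilde c)\|=O(d^j)$. We may therefore apply Lemma~\ref{l:jensen} to $\tilde f^j(\tilde c)\wedge\tilde c$ with $A=Cd^j$, for $1\le j\le q$. We also apply it to $\tilde b_0\wedge\tilde s$ with $A=C$, for $s\in S$. Let $Z_0$ consist of $0$ and the resulting zeros. Taking $h=r$, we get $\rho(f^jc,c)\ge\exp(-Cnd^j)$ and $\rho(b_0,S)\ge e^{-Cn}$ at $\la$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:three}, parts (1) and (2)]
For (1), apply Proposition~\ref{p:key} with $b=y_0=b_0$, $m=n$, $t=t_0$ and $Z=Z_0$.

Now let $b=a_k$. On a vertical disk put $Z_0=\{0\}$. By~\eqref{e:w}, we may assume that $\rho(a_k,S)>\rho_0$ at $0$, and it is enough to bound $\max_{|\la|\le r}\rho(a_n,a_k)$ from below. Since $\e_0<\rho_0/2$, Lemma~\ref{l:S} shows that $\rho(a_k,S)$ never equals $\rho_0$ on $\Omega$. Hence
\begin{equation}\label{e:away}
\rho(a_k,S)>\rho_0\quad\text{on }\Omega ,
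\end{equation}
and (a) holds as soon as $Z\supset Z_0$.

Choose a unitary coordinate in which $a_k(0)=-1$. Apply Lemma~\ref{l:jensen} to $\tilde a_k\wedge\tilde x$, for $x=0,1,\infty$ in this coordinate. It shows that $a_k$ takes these three values at most $Cd^k$ times in $U_2$. Let $Z$ be the union of $Z_0$ and these parameters. Then $a_k$ is tame over every admissible disk. So (b) holds with $y_0=a_k$, $m=n$ and $t=t_0$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:three}, part (3)]
Let $p=n-k$. By (2) we may assume that $p\le n/2$, and as above that~\eqref{e:away} holds. Let $n'\in[n/2,n]$ be a multiple of $p$, and put $r'=L^{-2n'}$.

\medskip\noindent\emph{Step 1: $f^p$ is nowhere too close to the identity.}
Let $\la$ be $n'$-regular, and let $z$ satisfy $\rho(z,S)>\rho_0$. Use a unitary coordinate centered at $z$. Part (2), applied to the corresponding vertical disk and to the integer $n'$, gives a point $z'$ with $|z'|\le Hr'$ and $W_{n'}(\la,z')\le e^{Cn^{3/4}}$. We have $\rho(z',S)\ge\rho_0/2$ and $\rho(f^{n'}z',z')\le nL^n\rho(f^pz',z')$. Hence
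\begin{equation}\label{e:vert}
\rho(f^p_\la z',z')\ge2e^{-A},\qquad A=e^{Cn^{3/4}}.
\end{equation}
We fix this value of $A$, and set $t=n^2At_0$.

\medskip\noindent\emph{Step 2: a perturbation whose fixed points rarely collide.}
In the standard coordinate, put $g_\la=f_\la^p+\e$ with $|\e|\le e^{-t}$. This map is $2L^p$-Lipschitz, and $\rho(g_\la,f^p_\la)\le e^{-t}$. Since $0,1,\infty$ are strictly preperiodic under $f_{\la_*}$, we have
\begin{equation}\label{e:three}
\rho(g_{\la_*}x,x)\ge1/C\quad\text{for }x=0,1,\infty.
\end{equation}
In particular the fixed points of $g_{\la_*}$ satisfy $|z|\le CL^p$. They are the solutions of $\Psi(z)=\e$, where $\Psi(z)=z-f^p_{\la_*}(z)$. The image under $\Psi$ of the set $\{|z|\le CL^p,\ |\Psi'(z)|\le e^{-2t}\}$ has area at most $CL^{2p}e^{-4t}<\pi e^{-2t}$. We choose $\e$ outside this image.

Let $\Pi(\la)$ be the product of the numbers $1-g_\la'(z)$ over the $d^p+1$ fixed points of $g_\la$, counted with multiplicity, where $g'_\la(z)$ stands for the multiplier. This symmetric function of the multipliers is holomorphic on $\dd$. It satisfies $|\Pi|\le(1+2L^p)^{d^p+1}$. The parameter $\la_*$ corresponds to $1/2$, so $|\Pi(1/2)|\ge e^{-2t(d^p+1)}$ by the choice of $\e$. By Lemma~\ref{l:jensen}, $\Pi$ has at most $Ctd^p$ zeros in $U_2$.

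The same lemma, applied to lifts and combined with~\eqref{e:three}, shows that $g_\la$ fixes one of $0,1,\infty$ for at most $Cd^p$ parameters in $U_2$. Let $Z$ be the union of $Z_0$ and these two sets. Then $|Z|\le e^{Cn^{3/4}}d^p$. If $D$ is admissible, the fixed points of $g_\la$ form $d^p+1$ disjoint holomorphic graphs $x_i$ over $\kappa D$. They omit $0,1,\infty$, so they are tame over $D$.

\medskip\noindent\emph{Step 3: $a_k$ follows one of these graphs.}
Let $D$ and $F$ be as in Proposition~\ref{p:key}. Take $\la\in F$ and $z=a_k(\la)$, so that $\rho(g_\la z,z)\le2e^{-t}$. Step~1 applies, by Lemma~\ref{l:regular} and~\eqref{e:away}. In the unitary coordinate centered at $z$, put
$$\phi(\zeta)=g_\la(2Hr'\zeta)-2Hr'\zeta .$$
Since $L^pr'\le L^{-n/2}$, this function is holomorphic and bounded by $1$ on $\dd$. We have $|\phi(0)|\le4e^{-t}$, while $\max_{|\zeta|\le1/2}|\phi|\ge e^{-A}$ by~\eqref{e:vert}.

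If $\phi$ had no zero in $\{|\zeta|<e^{-nt_0}\}$, Lemma~\ref{l:jensen} would give $|\phi(0)|\ge e^{-CAnt_0}>4e^{-t}$. Hence $\min_i\rho(a_k,x_i)<e^{-nt_0}$ on $F$. By Lemma~\ref{l:track}, one of the $x_i$, which we call $y_0$, satisfies $\rho(a_k,y_0)\le e^{-t_0}$ on $F$. Finally $\rho(f^py_0,y_0)\le e^{-t}$ on $8D$, so that
$$\rho(a_n,a_k)\le(L^p+1)\rho(a_k,y_0)+e^{-t}.$$
Thus (b) holds with $m=k$, and Proposition~\ref{p:key} gives (3).
\end{proof}

\section{The convergence theorems}\label{s:cv}

\subsection{The active case}

\begin{prop}\label{p:L1}
Assume that the family is prepared and that $T\neq0$. Let $b_0\notin S$ be a marked point, and let $s\in S$. On every compact set we have
$$\|\log\rho(a_n,b_0)\|_{L^1}\le Ce^{Cn^{3/4}},\qquad\|w_{n,k}\|_{L^1}\le Ce^{Cn^{3/4}}d^{\min(k,n-k)},\qquad\|\log\rho(a_n,s)\|_{L^1}\le C\delta_s^n ,$$
provided $a_n\not\equiv b_0$ in the first estimate.
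\end{prop}

\begin{proof}
The statement is local, and each of these functions is locally integrable. For the first two estimates we may thus work on the ball $V$ of Section~\ref{s:main}, with $n$ large.

Let $h$ be $\log\rho(a_n,b_0)$ or $-w_{n,k}$, and let $M\ge1$ be the corresponding bound in Proposition~\ref{p:three}. Near $\overline V$ we have $h\le C$ and $dd^ch\ge-CL^{2n}dd^c\|\la\|^2$. Every $v\in V$ is the center of a horizontal test disk. So for a suitable constant $C_2$, the ball $\mathbb B$ of center $v$ and radius $C_2r$ contains a point $\la'$ with $h(\la')\ge-M$.

On the ball of center $\la'$ and radius $2C_2r$, the function $h+CL^{2n}\|\la-\la'\|^2$ is psh and at most $C$. The submean inequality at $\la'$ gives $\int_{\mathbb B}|h|\le CM\operatorname{vol}(\mathbb B)$. We conclude by covering $V$ with such balls, with bounded overlap.

For the last estimate, let $s'\in S$ be the predecessor of $s$ in its cycle, and let $\nu$ be the generic local degree of $f$ at $s'$. Exactly $\nu$ of the marked preimages of $s$ are equal to $s'$, and the others are not in $S$. By~\eqref{e:factor} and the first estimate,
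$$\|\log\rho(a_n,s)\|_{L^1}\le\nu\,\|\log\rho(a_{n-1},s')\|_{L^1}+Ce^{Cn^{3/4}}.$$
A product of $j$ consecutive local degrees along the cycle is at most $C\delta_s^j$. Iterating, we get the bound $C\sum_{j\le n}\delta_s^{n-j}e^{Cj^{3/4}}$. It is $O(\delta_s^n)$ because $\delta_s>1$.
\end{proof}

By Lemma~\ref{l:prepared} and the remarks following it, these estimates hold locally in any family with $T\ne0$.

\begin{proof}[Proof of Theorem~\ref{t:target}]
By~\eqref{e:PL} and~\eqref{e:T}, locally $[a_n=b]-d^nT=dd^c(\log\rho(a_n,b)+O(1))$. Use a partition of unity, integrate by parts, and apply Proposition~\ref{p:L1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} in the case where $T\ne0$]
Let $p=n-k$. Locally we have
$$[a_n=a_k]=(d^n+d^k)T+dd^c\Big(-w_{n,k}+\sum_{s\in S_p}\log\rho(a_k,s)+O(1)\Big),$$
and $[a_k=s]=d^kT+dd^c(\log\rho(a_k,s)+O(1))$. Subtracting as in~\eqref{e:per}, we obtain
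$$[\Per(n,k)]-\big(d^n+(1-\mathsf e_p)d^k\big)T=dd^c\Big(-w_{n,k}+\sum_{s\in S_p,\ \delta_s<d}\log\rho(a_k,s)+O(1)\Big).$$
We conclude as in the previous proof.
\end{proof}

\subsection{The passive case}
We use the following classification~\cite[Theorem~4]{DF}. It is stated there for critical points, but it holds with the same proof for any marked point, see also~\cite[Section~2]{CR}. \emph{Suppose that $a$ is passive on a connected manifold, and is preperiodic at some parameter but not persistently. Then the parameters at which $a$ is preperiodic form a closed subvariety. Moreover, either $a$ is attracted at all parameters by a persistently attracting cycle, or its orbit enters at all parameters the linearization domain of a persistent irrationally neutral cycle.}

\begin{proof}[Proof of Theorem~\ref{t:main} in the case where $T=0$]
The point $a$ is passive. It is enough to show that the mass of $[\Per(n,k)]$ is locally $O(n+\delta^k)$. This is trivial if $a$ is never preperiodic.

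Consider first the neutral case. A given compact set meets finitely many irreducible components of the above subvariety, so we only have to bound the multiplicity along each of them. At a point $\la_0$ of such a component, some $a_j$ lies on the neutral cycle. Let $z(\la)$ be the periodic point which continues $a_j(\la_0)$. The cycle contains no critical point, and its multiplier is not a root of unity. So for $k\ge j$, the germ of $[a_n=a_k]$ at $\la_0$ is either zero or that of $[a_j=z]$. For $k<j$, we use $[a_n=a_k]\le[a_{n+j}=a_{k+j}]$.

Consider next the attracting case. If the cycle is persistently exceptional, then $\Per(n,k)$ is empty. Otherwise, fix by normality a small ball on which the image of each $a_j$ has diameter at most $1/10$. If the divisor $[a_n=a_k]$ meets this ball, it is defined there by a holomorphic function $\phi$ with $\rho(a_n,a_k)\le|\phi|\le1$.

Choose $\la_1$ near the center of the ball, at which $a$ is not preperiodic and the cycle has its generic local degree. The theorems of Koenigs and B\"ottcher show that at $\la_1$, for all $n>k$,
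$$\rho(a_n,a_k)\ge C^{-1}\rho(a_k,\text{cycle})\ge\exp\big(-C(k+\delta^k)\big).$$
Jensen's formula then bounds the mass of $[\phi=0]$ in a smaller ball by $C(k+\delta^k)$.
\end{proof}

\begin{exam}\label{ex:sharp}
In the family $z^d+\la$ with $a=0$, the parameter $\la=0$ belongs to every $\Per(n,k)$ and lies outside $\supp T$. For a suitable $\varphi$, the left hand side in Theorem~\ref{t:main} is therefore at least $1$. So no speed better than $d^{-n}$ is possible.

Now take a constant family over $\PP^1$ with $a(\la)=\la$, where $f$ has a superattracting fixed point of local degree $\delta<d$. This point lies outside $\supp T$, and it has multiplicity $\delta^k$ in $\Per(n,k)$. So the term $\delta^k$ cannot be reduced.
\end{exam}

\end{document}
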